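\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dff}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bD}{\mathbf D}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Inc}{\operatorname{Inc}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title[Hypersurfaces in abelian varieties]{A short proof of the Shafarevich
conjecture for hypersurfaces in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lawrence and Sawin proved that an abelian variety of dimension at least $4$
over a number field contains, up to translation, only finitely many smooth
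hypersurfaces of a given ample class with good reduction outside a given finite
set of primes. We give a short proof that works in every dimension at least
$2$. It follows the $p$-adic method of Lawrence and Venkatesh, but uses no
monodromy groups, no perverse sheaves and no Ax--Schanuel theorem. We twist de
Rham cohomology by a rank one connection and let the connection tend to
infinity. In the limit the period map is the exponential of a diagonal matrix,
and the transcendence needed by the method reduces to the linear independence
of exponential functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, $S$ a finite set of its primes, and $A$ an abelian
variety over $K$ that extends to an abelian scheme $\mathcal A$ over
$\cO_{K,S}$. A hypersurface $H\subset A$ defined over $K$ has \emph{good
reduction outside $S$} if its closure in $\mathcal A$ is smooth over
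$\cO_{K,S}$. We prove the following.

\begin{thm}[Theorem \ref{main}]\label{intro}
Let $\dim A\geq 2$, and let $\phi$ be an ample N\'eron--Severi class on $A$.
The smooth hypersurfaces of class $\phi$ with good reduction outside $S$ form
finitely many orbits under translation by $A(K)$.
\end{thm}

For $\dim A\geq4$ this is the main theorem of Lawrence and Sawin \cite{LS}. For
$\dim A=3$ they prove it when $\phi^3$ is not divisible by any member of an
explicit sequence of binomial coefficients; we need no such restriction. For
$\dim A=2$ they deduce it from Faltings's finiteness theorem for curves
\cite{Faltings}. Our argument treats all these cases together.

\vspace{10pt}

The proof in \cite{LS} is based on the method of Lawrence and Venkatesh
\cite{LV}. It computes the Tannakian group of a hypersurface under sheaf
convolution, and deduces big monodromy over every subvariety of the moduli
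space on which the hypersurface varies modulo translation. It then applies the
Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}. Non-semisimple Galois
representations are controlled by estimates on flag varieties of disconnected
reductive groups, and by inequalities between Eulerian numbers. The later
extensions to other varieties \cite{JKLM,KM,KM2,Lu} follow the same plan.

We keep the arithmetic framework of \cite{LV}: Faltings's finiteness lemma for
Galois representations, the $p$-adic period map, and the constraint that purity
places on subrepresentations. From \cite{LS} we take the idea of twisting by
torsion characters of $\pi_1(A)$, the use of many characters in one Frobenius
orbit, and the reduction to hypersurfaces with trivial stabilizer. The steps
listed in the previous paragraph are replaced by one degeneration argument. No
result of \cite{LS} or of its extensions is used.

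\subsection{Outline of the proof}

Let $n=\dim A$. It is enough to consider hypersurfaces with trivial stabilizer
in one linear system. Suppose infinitely many of them have good reduction.
Their $p$-adic analytic closure then contains a nonconstant formal arc. We work
along this arc, and never pass to its Zariski closure.

A torsion character $\chi$ attaches to each hypersurface $H$ a Galois
representation on $H^{n-1}(H,\chi)$, whose dimension $N$ does not depend on
$\chi\neq1$. Crystalline Frobenius identifies the de Rham realizations belonging
to the characters in a Frobenius orbit. From $c$ such characters we obtain $c$
Hodge filtrations on a single $N$-dimensional space. There are two cases.
\begin{enumerate}
\item[(a)] Infinitely many of the representations are irreducible. By
Faltings's lemma infinitely many are isomorphic, and their $c$-tuples of
filtrations lie in one $GL_N$-orbit.
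\item[(b)] Infinitely many are reducible. By purity, a subrepresentation has at
least the average Hodge slope for a positive proportion of the conjugates of
$\chi$. We can therefore choose the $c$ characters so that a single subspace
destabilizes all $c$ filtrations.
\end{enumerate}
In both cases there are $c$ conditions on the filtrations, and fewer than $N^2$
parameters with which to satisfy them. We show that this is impossible along
the arc when $c=N^2$ and the characters are sufficiently general.

\subsection{Degeneration of the period map}

Torsion characters are Zariski dense in the space of line bundles with
integrable connection on $A$. After a slight enlargement, the conditions in (a)
and (b) are Zariski closed conditions on $c$ such connections. So it suffices to
find one $c$-tuple of connections, torsion or not, for which they fail.

We take connections of the form $\nabla+\omega/\hbar$, where $\omega$ is an
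invariant $1$-form, and rescale the parameter of the arc by $t=\hbar s$. At
$\hbar=0$ the cohomology has a basis indexed by the zeros of $\omega|_H$, and
the period map becomes $s\mapsto\exp(s\Theta)F$ with $\Theta$ diagonal. Two
geometric facts finish the argument: the entries of $\Theta$ are distinct, and
no coordinate subspace destabilizes $F$.

The tools in this step are old. The deformation to $\hbar=0$ is that of Deligne
and Simpson \cite{Simpson}, and the rescaling is the leading term of the WKB
approximation. The limiting Koszul complex appears in the generic vanishing
theory of Green and Lazarsfeld \cite{GL}; see also \cite{PS}. The slope of a
filtered subspace is used as in \cite{FW}. In proving that the entries of
$\Theta$ are distinct we extend a rational map $H\dashrightarrow A$ and apply
the Lefschetz theorem. This device is borrowed from the proof in \cite{LS},
following Kr\"amer \cite{Kramer}, that the Tannakian group is simple.

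\subsection{Outline of the paper}

Sections \ref{sec:coh}--\ref{sec:per} are geometric. The first two establish
the two facts just mentioned, and Section \ref{sec:per} carries out the
degeneration. Section \ref{sec:tors} returns from general connections to
Frobenius orbits of torsion characters. Section \ref{sec:arith} contains the
arithmetic argument, and Section \ref{sec:main} deduces Theorem \ref{intro}.

\section{The twisted cohomology of a hypersurface}\label{sec:coh}

In Sections \ref{sec:coh}--\ref{sec:per}, $A$ is an abelian variety of
dimension $n\geq2$ over an algebraically closed field $k$ of characteristic
zero, and $L$ is an ample line bundle on $A$. Let $X\subset|L|$ be the open set
of smooth members, which we assume nonempty. Let $Y\subset A\times X$ be the
universal hypersurface, with projection $f\colon Y\to X$ and fibers $H_x$. The
fibers are irreducible, and their canonical bundle is the restriction of $L$.

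Put $\fa=\operatorname{Lie}A$, so that $\fa^*=H^0(A,\Omega^1_A)$. Let
$\widehat A$ be the dual abelian variety and
$\widehat A^\circ=\widehat A\smallsetminus\{0\}$. Recall from \cite{Mumford}
that a line bundle $P\in\widehat A^\circ$ has no cohomology, that an ample line
bundle has nonzero cohomology exactly in degree $0$, and that the polarization
$\lambda_L\colon A\to\widehat A$ is an isogeny.

\begin{lem}\label{vanishing}
Let $H=H_x$ and $P\in\widehat A^\circ$. Then $H^j(H,\Omega^i_H\otimes P)=0$
unless $i+j=n-1$. The numbers $h^i=\dim H^{n-1-i}(H,\Omega^i_H\otimes P)$ do not
depend on $x$ or $P$, and $h^i=h^{n-1-i}$. Restriction gives an isomorphism
$H^0(A,L\otimes P)\cong H^0(H,\Omega_H^{n-1}\otimes P)$, so $h^{n-1}>0$.
\end{lem}

\begin{proof}
For $m\geq0$, the bundle $L^{-m}\otimes P$ has no cohomology on $A$ in degrees
less than $n$. Hence it has none on $H$ in degrees less than $n-1$. In the exact
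sequence
\[0\to\Omega_H^{i-1}\otimes L^{-1}\to\Omega^i_A|_H\to\Omega_H^i\to0\]
the middle term is trivial. Induction on $i$ gives
$H^j(H,\Omega^i_H\otimes L^{-m}\otimes P)=0$ for $i+j<n-1$ and $m\geq0$. Serre
duality gives the required vanishing for $i+j>n-1$. Thus $h^i$ is, up to sign,
an Euler characteristic, and so is constant on $X\times\widehat A^\circ$. The
symmetry follows from Serre duality. The last assertion holds because $P$ has
no cohomology on $A$.
\end{proof}

Put $N=\sum h^i$ and $\mu=(n-1)/2$. Let $\Fl$ be the variety of filtrations
$k^N=F^0\supset\dots\supset F^n=0$ with $\dim F^i/F^{i+1}=h^i$. For a subspace
$W$, put
\[\deg_FW=\sum_{i\geq1}\dim(W\cap F^i).\]
The symmetry of the $h^i$ gives $\deg_Fk^N=\mu N$.

\begin{dff}
A subspace $W$ \emph{destabilizes} $F$ if it is nonzero and proper, and
$\deg_FW\geq\mu\dim W$.
\end{dff}

\subsection{A family of complexes}\label{complexes}

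Take $P\in\widehat A^\circ$, an integrable connection $\nabla$ on $P$, a form
$\omega\in\fa^*$ and a scalar $\hbar$. Set
\[C^\bullet=(\Omega^\bullet_{Y/X}\otimes P,\ \hbar\nabla+\omega\wedge),
\qquad V=R^{n-1}f_*C^\bullet.\]
By Lemma \ref{vanishing}, the first page of the Hodge spectral sequence is
locally free and concentrated in total degree $n-1$. So $V$ is a vector bundle
of rank $N$, with a Hodge filtration $F$ by subbundles whose graded ranks are
the $h^i$. Both commute with base change. The same holds when
$(P,\nabla,\omega,\hbar)$ varies in an algebraic family.

The same formula defines a differential on $\Omega_Y^\bullet\otimes P$. As in
\cite{KO}, dividing by the forms with at least two factors from $X$ gives an
exact sequence of complexes
\begin{equation}\label{KO}
0\to f^*\Omega^1_X\otimes C^\bullet[-1]\to\widetilde C^\bullet\to C^\bullet\to0.
\end{equation}
Its connecting map $D\colon V\to\Omega_X^1\otimes V$ satisfies
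$D(gv)=\hbar\,dg\otimes v+g\,Dv$. When $\hbar\neq0$, rescaling $i$-forms by
$\hbar^i$ identifies $(V,F)$ with the filtered de Rham cohomology of
$(P,\nabla+\omega/\hbar)$, and identifies $D/\hbar$ with its Gauss--Manin
connection.

\subsection{The fiber at $\hbar=0$}

Fix $H=H_x$, and let
\[\Lambda=\{(y,\omega)\in H\times\fa^*:\omega(T_yH)=0\}\]
be its conormal bundle. This is an irreducible variety of dimension $n$. Its
fiber over $\omega$ is the zero scheme $\Gamma_\omega$ of the $1$-form
$\omega|_H$. The Gauss map $H\to\mathbb P^{n-1}$ pulls $\cO(1)$ back to $L|_H$,
so it is finite and surjective. Hence $\Lambda\to\fa^*$ is finite \'etale over a
dense open set $U\subset\fa^*$.

A tangent vector $\xi\in T_xX$ gives a section of the normal bundle of $H$: lift
$\xi$ to a tangent vector $(a,\xi)$ of $Y$ at $(y,x)$, and take the class of $a$
in $\fa/T_yH$. This section is zero only if $\xi=0$. It defines a function
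$u_\xi(y,\omega)=\omega(a)$ on $\Lambda$.

\begin{lem}\label{higgs}
For $\hbar=0$ and $\omega\in U$, there is a natural isomorphism
\[V_x\cong\bigoplus_{y\in\Gamma_\omega}(L\otimes P)_y.\]
Under it, the inclusion of $F^{n-1}=H^0(A,L\otimes P)$ is evaluation, and
$D_\xi$ acts on the summand indexed by $y$ as the scalar $u_\xi(y,\omega)$.
\end{lem}

\begin{proof}
All differentials are now $\cO_Y$-linear. On $H$, the complex $C^\bullet$ is the
Koszul complex of a regular section. Its only cohomology sheaf is
$(\Omega_H^{n-1}\otimes P)|_{\Gamma_\omega}$, in degree $n-1$. So restriction to
$\Gamma_\omega$ gives the isomorphism and the description of $F^{n-1}$.

Restrict \eqref{KO} to a point $y\in\Gamma_\omega$. The two outer complexes have
zero differential there, and the connecting map is wedge product with
$\omega|_Y$. At $(y,x)$ this form is the pullback of the covector
$\xi\mapsto u_\xi(y,\omega)$.
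\end{proof}

In particular $\Gamma_\omega$ has $N$ points. A \emph{coordinate subspace} is a
sum of some of the $N$ lines in Lemma \ref{higgs}.

\begin{prop}\label{stable}
For $\hbar=0$ and $(P,\omega)$ in a dense open subset of
$\widehat A^\circ\times U$, no coordinate subspace of $V_x$ destabilizes $F$.
\end{prop}

\begin{proof}
Let $U'\to U$ be a Galois closure of $\Lambda|_U\to U$. Over $U'$ the zeros are
labeled $1,\dots,N$. The Galois group permutes the labels transitively, because
$\Lambda$ is irreducible. It suffices to prove the assertion at the generic
point of $\widehat A^\circ\times U'$. Partition the labels into nonempty sets
$I$ and $J$, with coordinate subspaces $V_I$ and $V_J$.

Fix $i$ and put $m=\dim F^i$. Call a set $B$ of labels a \emph{basis} if the
projection $F^i\to V_B$ is an isomorphism. Since $F^i$ is defined over
$\widehat A^\circ\times U$, the Galois group permutes the bases. So every label
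belongs to the same proportion $m/N$ of them, and the average of $|B\cap J|$ is
$m|J|/N$. The rank of $F^i\to V_J$ is the maximum of $|B\cap J|$. Therefore
\begin{equation}\label{average}
\dim(F^i\cap V_I)\leq m|I|/N.
\end{equation}
If equality holds, then $|B\cap J|$ is independent of $B$. The same is then true
of $|B\cap I|$, so equality also holds with $J$ in place of $I$, and
$F^i=(F^i\cap V_I)\oplus(F^i\cap V_J)$.

Summing \eqref{average} over $i\geq1$ gives $\deg_FV_I\leq\mu|I|$. Suppose that
equality holds. Then the projector onto $V_I$ preserves the subbundle $F^{n-1}$
at the generic point, and hence everywhere. Fix a point of $U'$. As $P$ varies,
$F^{n-1}$ is the restriction to $\widehat A^\circ$ of the Fourier--Mukai
transform $\widehat L$, the vector bundle on $\widehat A$ with fibers
$H^0(A,L\otimes P)$. Since $n\geq2$, the projector extends across the origin to
an endomorphism of $\widehat L$. The Fourier--Mukai transform is an equivalence
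of derived categories \cite[Theorem 2.2]{Mukai}, so
$\operatorname{End}\widehat L=\operatorname{End}L=k$. Thus the projector acts on
$\widehat L$ as $0$ or as $1$.

In either case, some point $y\in\Gamma_\omega$ is a base point of $L\otimes P$
for every $P\in\widehat A^\circ$. This is impossible, because a general
translate of $H$ misses $y$.
\end{proof}

\section{Hypersurfaces moving along an arc}\label{sec:move}

A hypersurface is \emph{primitive} if no nonzero geometric point of $A$
translates it to itself. An \emph{arc} is a point $x\in X(k[[t]])$. A tangent
vector $\xi$ to $X$ is \emph{separating} if, for general $\omega$, the function
$u_\xi$ takes $N$ distinct values on $\Gamma_\omega$.

\begin{prop}\label{separating}
Let $x$ be a nonconstant arc with $H_{x(0)}$ primitive. Then, over an algebraic
closure of $k((t))$, the tangent vector $\xi=dx/dt$ is separating.
\end{prop}

\begin{proof}
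Choose $\omega_0$ with simple zeros on $H_{x(0)}$, and a basis $e_1,\dots,e_n$
of $\fa^*$. Put $R=k[[t,w_1,\dots,w_n]]$ and $\omega=\omega_0+\sum w_ie_i$. The
zeros of $\omega_0$ lift to zeros $y_1,\dots,y_N\in A(R)$ of $\omega$ on
$H_{x(t)}$. Let $H$ be the generic fiber of $H_{x(t)}$, a hypersurface over
$k((t))$. Over that field $\omega$ is a generic $1$-form, so each $y_a$ is a
generic point of $H$.

Write $\partial_i=\partial/\partial w_i$. We regard derivatives of points of
$A(R)$ as elements of $\fa\otimes R$. They are additive in the point, and mixed
partial derivatives commute because invariant forms are closed. The vectors
$\partial_iy_a$ span $T_{y_a}H=\ker\omega$. The value of $u_\xi$ at
$(y_a,\omega)$ is $u_a=\omega(\partial_ty_a)$. Since $\omega(\partial_iy_a)=0$,
we have
\[\partial_iu_a=e_i(\partial_ty_a)+\partial_t\bigl(\omega(\partial_iy_a)\bigr)
=e_i(\partial_ty_a).\]
Consequently
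\begin{equation}\label{velocity}
u_a=u_b\quad\Longrightarrow\quad\partial_ty_a=\partial_ty_b.
\end{equation}

Define $\beta\colon H\to\mathbb P^n$ by $y\mapsto[\omega':u_\xi(y,\omega')]$,
where $\omega'$ is any nonzero conormal vector at $y$. The Gauss map factors
through $\beta$, so $\beta$ is finite. Its fiber through $y_a$ is
$\{y_b:u_b=u_a\}$. Let $m$ be the degree of $\beta$ onto its image, and suppose
for a contradiction that $m>1$.

Summing the points in the fibers of $\beta$ gives a rational map
$\psi\colon H\dashrightarrow A$ over $k((t))$, with
\[\psi(y_a)=\sum_{b\,:\,u_b=u_a}y_b.\]
A rational map from a smooth variety to an abelian variety is a morphism, so
$\psi$ is defined everywhere. Apply $\partial_i$ and then $\omega$ to this
formula. We find that $d\psi$ carries $T_yH\subset\fa$ into itself for generic
$y$, and hence for all $y$.

It follows that $d\psi$ is multiplication by a constant $\alpha\in k((t))$. For
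$n=2$, this holds because $TH$ is a line bundle on a projective curve. For
$n\geq3$, every global $1$-form on $H$ comes from $A$, by the Lefschetz theorem.
So $d\psi$ is the restriction of a linear endomorphism of $\fa$. The Gauss map
is surjective, so this endomorphism preserves every hyperplane and is a scalar.

Suppose $\alpha\neq0$. Choose $a\neq b$ with $u_a=u_b$. Differentiating
$\psi(y_a)=\psi(y_b)$ gives $\partial_iy_a=\partial_iy_b$ for all $i$. Together
with \eqref{velocity}, this shows that $y_b-y_a$ is a nonzero constant
$z\in A(k)$. Since $y_a$ is generic, $H+z=H$. Specializing to $t=0$ contradicts
primitivity.

Suppose $\alpha=0$. Then $\psi$ is constant, with value $z\in A(k((t)))$. By
\eqref{velocity}, $\partial_ty_a=\partial_tz/m$. So the normal vector field
given by $\xi$ is that of the infinitesimal translation by $\partial_tz/m$. But
$\xi$ does not change the line bundle $\cO(H)$, and $\lambda_L$ is \'etale.
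Hence $\partial_tz=0$ and $\xi=0$, although $x$ is nonconstant.
\end{proof}

\section{Period maps and their degeneration}\label{sec:per}

Let $G$ be the moduli space of line bundles with integrable connection on $A$.
It is a connected commutative algebraic group, an extension of $\widehat A$ by
$\fa^*$, and it carries a universal object \cite{MM}. Let $G^\circ\subset G$ be
the preimage of $\widehat A^\circ$.

For $\eta=(P,\nabla)\in G^\circ$, let $V_\eta$ be the bundle of
\S\ref{complexes} with $\hbar=1$ and $\omega=0$. Its pullback along an arc $x$
has a horizontal basis. In that basis the Hodge filtration is a point
\[\Phi_\eta\in\Fl(k[[t]]),\]
well defined up to $GL_N(k)$. We call it the \emph{period map} of $\eta$ along
$x$.

\subsection{Constrained tuples}

The next definition covers cases (a) and (b) of the introduction at once. Put
\[c=N^2,\qquad Q=\Fl\ \sqcup\coprod_{0<m<N}\Gr(m,N).\]
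Say that $q\in Q$ is \emph{incident} to $F\in\Fl$ if $q=F$, or if $q$ is a
subspace that destabilizes $F$. Incidence is a closed, $GL_N$-invariant
relation. For a closed set $Z\subset Q^c$, define
\[\Inc(Z)=\{(F_j)\in\Fl^c:\text{for some }(q_j)\in Z,\text{ each }q_j
\text{ is incident to }F_j\}.\]
This is closed, since $Z$ is projective.

Embed $Q^c$ in a projective space by the Pl\"ucker and Segre embeddings, so that
$GL_N^c$ acts linearly. An orbit of the diagonal $GL_N$ is the image of an open
subset of $\mathbb P^{N^2-1}$ under forms of bounded degree. So its closure has
dimension less than $c$ and degree at most some $\delta$, which depends only on
the $h^i$. Call a closed equidimensional subset of $Q^c$ \emph{small} if it has
dimension less than $c$ and degree at most $\delta$.

\begin{dff}
A tuple $(\Phi_1,\dots,\Phi_c)\in\Fl^c(k[[t]])$ is \emph{constrained} if it
factors through $\Inc(Z)$ for some small $Z$.
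\end{dff}

This property is unchanged by the action of $GL_N(k)^c$, and by rescaling $t$.

\begin{lem}\label{closed}
Let $B$ be an affine variety and $\Phi\in\Fl^c(\cO(B)[[t]])$. The points
$b\in B(k)$ for which $\Phi_b$ is constrained form a closed set.
\end{lem}

\begin{proof}
The small sets are the supports of the cycles parametrized by a finite union
$\mathcal C$ of Chow varieties. This is projective, and the universal support is
closed in $\mathcal C\times Q^c$ \cite[I.3]{Kollar}. Hence
$\{(Z,F):F\in\Inc(Z)\}$ is closed in $\mathcal C\times\Fl^c$. Locally on $B$,
substitute homogeneous coordinates of $\Phi$ into the equations of this set, and
equate the coefficient of each power of $t$ to zero. This defines a closed
subset of $\mathcal C\times B$. Its image in $B$ is closed, and is the set in
question.
\end{proof}

\begin{lem}\label{exponential}
Let $\Theta=\operatorname{diag}(u_1,\dots,u_N)$ have distinct entries. Suppose
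that no coordinate subspace of $k^N$ destabilizes $F\in\Fl$. Let
$a_1,\dots,a_c\in k$ be linearly independent over $\Q(u_1,\dots,u_N)$. Then the
tuple $(\exp(a_js\Theta)F)_j\in\Fl^c(k[[s]])$ is not constrained.
\end{lem}

\begin{proof}
Let $T$ be the torus with character group $\sum\Z u_i\subset k$. It acts on
$k^N$ through the distinct characters $u_1,\dots,u_N$, so the $T$-stable
subspaces are the coordinate subspaces.

We claim that no $q\in Q$ is incident to every point of $TF$. The subspaces with
this property form a closed $T$-stable subset of the Grassmannians. If it were
nonempty, Borel's fixed point theorem would give a destabilizing coordinate
subspace. If a flag had this property, then $T$ would fix $F$, and $F^{n-1}$
would be a destabilizing coordinate subspace. This proves the claim.

Let $Z$ be small. By the claim, for each $(q_j)\in Z$, the tuples $(g_j)\in T^c$
with every $q_j$ incident to $g_jF$ have codimension at least $c$. Since
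$\dim Z<c$, the closed set
\[\{(g_j)\in T^c:(g_jF)_j\in\Inc(Z)\}\]
is not all of $T^c$.

On the other hand, $(\exp(a_js\Theta))_j$ is a $k[[s]]$-point of $T^c$. The
character $(v_1,\dots,v_c)$ takes the value $\exp(s\sum a_jv_j)$ on it. Distinct
characters give distinct exponents, and so give linearly independent power
series. Thus this point lies in no proper closed subset of $T^c$.
\end{proof}

\subsection{General connections}

\begin{thm}\label{general}
Let $x$ be a nonconstant arc with $H_{x(0)}$ primitive. The tuples
$(\eta_1,\dots,\eta_c)$ for which $(\Phi_{\eta_1},\dots,\Phi_{\eta_c})$ is
constrained form a proper closed subset of $(G^\circ)^c$.
\end{thm}

\begin{proof}
Locally on $G^\circ$, choose a basis of $V_\eta$ at $t=0$ and extend it
horizontally, one power of $t$ at a time. The coefficients are regular functions
of $\eta$. So the set is closed by Lemma \ref{closed}. Suppose that it is all of
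$(G^\circ)^c$.

We first reduce to the case where the velocity at $t=0$ is separating. Let
$\kappa$ be an algebraic closure of $k((t))$, and consider the arc
$x(t+t')\in X(\kappa[[t']])$. For $\eta\in G^\circ(k)$ its period map is
$\Phi_\eta(t+t')$. So every $k$-rational tuple is constrained along the new arc.
These tuples are Zariski dense over $\kappa$, so by closedness every
$\kappa$-rational tuple is constrained. By Proposition \ref{separating}, the new
arc has separating velocity at $t'=0$. We replace $k$ by $\kappa$ and $x$ by
this arc.

Choose $(P,\omega)$ general for the hypersurface $H_{x(0)}$, and choose an
integrable connection $\nabla$ on $P$. Form the bundle $V$ of \S\ref{complexes}
with $\hbar$ as a variable, and pull it back to $k[\hbar][[t]]$. Finitely
generated projective modules over this ring are free. So $V$ has a basis in
which the Hodge filtration is a constant flag $F\in\Fl(k)$. After a constant
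change of basis, we may assume that at $\hbar=t=0$ the basis vectors span the
lines of Lemma \ref{higgs}. In this basis
\[D_{\partial_t}=\hbar\,\partial_t+\Theta(\hbar,t)\]
for a matrix $\Theta(\hbar,t)$ over $k[\hbar][[t]]$. By Lemma \ref{higgs}, the
matrix $\Theta_0=\Theta(0,0)$ is diagonal with distinct entries. By Proposition
\ref{stable}, no coordinate subspace destabilizes $F$.

Let $g(\hbar,s)\in GL_N(k[\hbar][[s]])$ be the solution of
\[\partial_sg=g\,\Theta(\hbar,\hbar s),\qquad g(\hbar,0)=1,\]
and put $\Psi(\hbar,s)=g(\hbar,s)F$. Then $\Psi(0,s)=\exp(s\Theta_0)F$. For
$\hbar\neq0$ and $t=\hbar s$, a section $v$ is horizontal exactly when
$\partial_sv=-\Theta(\hbar,\hbar s)v$, that is, when $gv$ is constant. Hence
\[\Psi(\hbar,s)=\Phi_{(P,\nabla+\omega/\hbar)}(\hbar s)\qquad(\hbar\neq0).\]

Choose $a_1,\dots,a_c$ as in Lemma \ref{exponential}. This is possible because
$k$ has infinite degree over any finitely generated subfield. Consider the tuple
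\[\bigl(\Psi(\hbar/a_j,\,a_js)\bigr)_{1\leq j\leq c}\in\Fl^c(k[\hbar][[s]]).\]
For $\hbar\neq0$ its entries are the period maps of the connections
$\nabla+a_j\omega/\hbar$, all evaluated at $t=\hbar s$. So it is constrained. By
Lemma \ref{closed} it is also constrained at $\hbar=0$, which contradicts Lemma
\ref{exponential}.
\end{proof}

\section{Torsion characters}\label{sec:tors}

Now assume that $k$ is isomorphic to $\C$, as $\overline\Q_p$ is. Let
$\Pi\subset G(k)$ be the subgroup of elements of $2$-power order. Throughout,
$r$ denotes a power of $2$.

The Riemann--Hilbert correspondence identifies $G(\C)$ with $(\C^\times)^{2n}$
as a complex Lie group. Any dense subset of the compact torus $(S^1)^{2n}$ is
Zariski dense in $G$. It follows that $\Pi$ is divisible and Zariski dense. It
also follows that the elements $b\in G(k)$ generating a Zariski dense subgroup
are Zariski dense.

\begin{lem}\label{torsion}
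Let $\sigma$ be an automorphism of $\Pi$ such that $\sigma^e-1$ is surjective
for every $e\geq1$. Let $Z\subset G^M$ be a proper closed subset. There are
integers $e_1,\dots,e_M$ such that the proportion of $\eta\in\Pi[r]$ with
$(\sigma^{e_1}\eta,\dots,\sigma^{e_M}\eta)\in Z$ tends to $0$ as $r\to\infty$.
\end{lem}

\begin{proof}
The set $\{(a,b)\in G^2:(a+\Z b)^M\subset Z\}$ is closed. Its second projection
is constructible, and contains no $b$ that generates a dense subgroup. So this
projection is not dense, and it misses some $b\in\Pi$. Choose $e\geq1$ with
$\sigma^eb=b$, and then $a\in\Pi$ with $\sigma^ea-a=b$. We have
$\sigma^{ei}a=a+ib$ for all $i\in\Z$. Hence there are $e_1,\dots,e_M$ for which
the homomorphism
\[\iota\colon\Pi\to G^M,\qquad\eta\mapsto(\sigma^{e_j}\eta)_j,\]
satisfies $\iota(a)\notin Z$.

Define the density of a closed set $W\subset G^M$ to be the upper limit, as
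$r\to\infty$, of the proportion of $\eta\in\Pi[r]$ with $\iota(\eta)\in W$.
Suppose $Z$ has positive density, and let $W\subset Z$ be a minimal closed subset
of positive density. For $\eta\in\Pi$ and large $r$, the sets $W$ and
$W+\iota(\eta)$ have equally many preimages in $\Pi[r]$. Two distinct translates
of this kind meet in a set of density zero, by minimality. So there are only
finitely many such translates. A divisible group has no proper subgroup of
finite index, so $W$ is stable under $\iota(\Pi)$. As $W$ meets $\iota(\Pi)$, it
contains $\iota(a)$. This is a contradiction.
\end{proof}

We identify $\Pi[r]$ with $\operatorname{Hom}(A[r],k^\times)$, by attaching to a
character the corresponding eigensheaf of $[r]_*(\cO_A,d)$. For nontrivial
$\eta\in\Pi[r]$, the bundle $V_\eta$ is then the $\eta$-eigenspace in the de
Rham cohomology $H^{n-1}_{dR}([r]^{-1}H_x)$, with its Hodge filtration and
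Gauss--Manin connection.

\section{Galois representations and integral points}\label{sec:arith}

We return to $K$, $S$ and $A$ as in the introduction, with $n=\dim A\geq2$. The
goal of this section is the following statement.

\begin{thm}\label{primitive}
Let $L$ be an ample line bundle on $A$. Only finitely many primitive smooth
hypersurfaces in $|L|(K)$ have good reduction outside $S$.
\end{thm}

We may enlarge $S$. So assume that $\cO_{K,S}$ is a principal ideal domain
containing $1/2$, and that $L$ extends to a relatively ample line bundle on
$\mathcal A$. Its sections form a free module, compatibly with base change. Let
$\mathcal X$ be the open subscheme of smooth members of the resulting projective
space over $\cO_{K,S}$, and let $d$ be its relative dimension. Every
$H\in|L|(K)$ has an equation that is nonzero modulo each prime outside $S$. The
zero scheme of this equation is flat, and so is the closure of $H$. Thus
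hypersurfaces with good reduction give points of $\mathcal X(\cO_{K,S})$.

Fix an odd prime $p$ that splits completely in $K$ and lies below no prime of
$S$. Put $k=\overline\Q_p$, and let $\sigma\in\Gal(k/\Q_p)$ lift Frobenius. For
an embedding $v\colon K\to\Q_p$, write $A_v$, $X_v$, $G_v$ and $\Pi_v$ for the
objects of the previous sections obtained by base change to $k$.

The element $\sigma$ acts on $A_v[r]$, and we let it act on $\Pi_v$ by
$\eta\mapsto\eta\circ\sigma^{-1}$. By Weil's theorem, no eigenvalue of $\sigma$
on the $2$-adic Tate module is a root of unity. So $\sigma^e-1$ is surjective on
$\Pi_v$ for all $e\geq1$, and Lemma \ref{torsion} applies.

\subsection{Galois representations and $p$-adic Hodge theory}\label{inputs}

Given $r$, let $K'=K(A[r])$, which is unramified above $p$. Let $E$ be the set
of embeddings $\tau\colon K'\to k$. For $x\in\mathcal X(\cO_{K,S})$ and a
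nontrivial character $\chi\colon A[r](K')\to k^\times$, let $\rho_{x,\chi}$ be
the representation of $\Gal(\overline K/K')$ on the $\chi$-eigenspace of
\[H^{n-1}_{et}\bigl(([r]^{-1}H_x)_{\overline K},\Q_p\bigr)\otimes k.\]
The variety $[r]^{-1}H_x$ has a smooth projective model over $\cO_{K,S}$. For
$\tau\in E$ with $\tau|_K=v$, put $\chi^\tau=\chi\circ\tau^{-1}\in\Pi_v[r]$.
Then $\sigma\tau$ also restricts to $v$, and
$\chi^{\sigma\tau}=\sigma(\chi^\tau)$.

We use three standard facts, all of which are also used in \cite{LV}.

\smallskip
\noindent\textbf{(F) Finiteness.} By Deligne \cite{Deligne}, Frobenius at a prime
outside $S$ and prime to $p$ acts on the cohomology group above with integral
characteristic polynomial, and its eigenvalues have weight $n-1$. Faltings's
lemma says that, for a fixed number field, dimension, weight and finite set of
ramified primes, there are only finitely many semisimple $\Q_p$-representations
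with these properties \cite[Lemma 2.3]{LV}. So for fixed $r$ and $\chi$, those
$\rho_{x,\chi}$ that are irreducible fall into finitely many isomorphism
classes.

\smallskip
\noindent\textbf{(C) Comparison.} Let $W$ be a representation of
$\Gal(\overline K/K')$ over $k$ that is crystalline above $p$. Fontaine's module
$\bigoplus_{w\mid p}D_{cris}(W|_{K'_w})$ is free over $K'\otimes_\Q k$. It
therefore splits into filtered $k$-vector spaces $\bD_\tau(W)$ of dimension
$\dim W$, indexed by $\tau\in E$. A subrepresentation gives a subspace with the
induced filtration. Frobenius gives $k$-linear isomorphisms
\begin{equation}\label{frobenius}
\bD_\tau(W)\cong\bD_{\sigma\tau}(W),
\end{equation}
which are natural in $W$ but need not respect the filtrations \cite{Fontaine}.
By the crystalline comparison theorem \cite{FaltingsCrys}, $\rho_{x,\chi}$ is
crystalline above $p$, and $\bD_\tau(\rho_{x,\chi})$ is the fiber of
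$V_{\chi^\tau}$ at $v(x)$ with its Hodge filtration.

\smallskip
\noindent\textbf{(H) Horizontality.} The de Rham cohomology of a smooth proper
family over a smooth $\Z_p$-scheme has a convergent horizontal basis on each
residue disk, and parallel transport between $\Z_p$-points of the disk commutes
with crystalline Frobenius \cite[\S3]{Ogus}; see also \cite[\S3.3]{LV}.

To apply this, take a residue disk in $\mathcal X(\Z_p)$, where $\cO_{K,S}$ maps
to $\Z_p$ by $v$. Write affine coordinates centered in the disk as
$pz_1,\dots,pz_d$. This identifies the disk with $\Z_p^d$. Put
\[\mathcal R=k\otimes_{\Q_p}\Q_p\langle z_1,\dots,z_d\rangle,\]
where the second factor is the Tate algebra. For every $r$, each
$V_{\chi^\tau}$ with $\tau|_K=v$ has a horizontal basis over $\mathcal R$. In
such bases, the isomorphisms \eqref{frobenius} for $W=\rho_{x,\chi}$ do not
depend on the point $v(x)$ of the disk.

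\smallskip
The next lemma is a form of the purity argument of \cite[Lemma 2.9]{LV}. Put
$\epsilon=1/(nN)$, and note that this does not depend on $r$.

\begin{lem}\label{purity}
Let $W$ be a nonzero proper subrepresentation of $\rho_{x,\chi}$. Then
$\bD_\tau(W)$ destabilizes the Hodge filtration for at least $\epsilon|E|$
embeddings $\tau$.
\end{lem}

\begin{proof}
Let $\theta$ be the determinant of the induction of $W$ to
$\Gal(\overline\Q/\Q)$. It is crystalline at $p$, and its filtration jumps in
degree $h=\sum_\tau\deg_F\bD_\tau(W)$. So the Tate twist $\theta(h)$ is
unramified at $p$. It is also unramified at almost all other primes, and hence
has finite order by the Kronecker--Weber theorem. Thus $\theta$ has weight $2h$.
The induced representation is pure of weight $n-1$ and has dimension
$|E|\dim W$, so $h=\mu|E|\dim W$.

The numbers $\deg_F\bD_\tau(W)-\mu\dim W$ therefore have sum zero. Each is at
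most $\mu N$, and each negative one is at most $-1/2$. If a proportion $\alpha$
of them is nonnegative, then $\alpha\mu N\geq(1-\alpha)/2$. This gives
$\alpha\geq1/((n-1)N+1)\geq\epsilon$.
\end{proof}

\subsection{Arcs from infinite sets}

\begin{lem}\label{arc}
Let $\Sigma\subset\Z_p^d$ be infinite. There are an infinite subset
$\Sigma'\subset\Sigma$ and a nonconstant $z(t)\in k[[t]]^d$, with
$z(0)\in\Sigma$, such that every $g\in\mathcal R$ with infinitely many zeros in
$\Sigma'$ satisfies $g(z(t))=0$.
\end{lem}

Here $g(z(t))$ is defined by the Taylor expansion of $g$ at $z(0)$.

\begin{proof}
By expanding in a $\Q_p$-basis of $k$, we need only treat
$g\in\Q_p\langle z\rangle$. This ring is Noetherian. So we can choose an infinite
$\Sigma'\subset\Sigma$ whose ideal $\mathfrak p$ is maximal among the ideals of
infinite subsets of $\Sigma$. Every $g$ with infinitely many zeros in $\Sigma'$
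then lies in $\mathfrak p$. In particular $\mathfrak p$ is prime.

Take $z_0\in\Sigma'$. Its maximal ideal strictly contains $\mathfrak p$, so the
completed local ring $\Q_p[[z-z_0]]/(\mathfrak p)$ has positive dimension. Choose
a quotient that is a one-dimensional domain. Its normalization is a power series
ring in one variable over a finite extension of $\Q_p$. The images of the
coordinates give $z(t)$.
\end{proof}

\subsection{Proof of Theorem \ref{primitive}}

Suppose that $\Sigma\subset\mathcal X(\cO_{K,S})$ is an infinite set of primitive
hypersurfaces.

\smallskip
\emph{Choice of the arcs.} After shrinking $\Sigma$, we may assume that for each
$v\colon K\to\Q_p$ the infinite set $v(\Sigma)$ lies in one residue disk. Apply
Lemma \ref{arc} to each $v$ in turn, shrinking $\Sigma$ each time. We obtain
nonconstant arcs $x_v\in X_v(k[[t]])$, centered at primitive hypersurfaces, with
the following property:
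\begin{enumerate}
\item[$(*)$] an element of $\mathcal R$ that vanishes at $v(x)$ for infinitely
many $x\in\Sigma$ vanishes on $x_v$.
\end{enumerate}
From now on, period maps of elements of $G_v^\circ$ are taken along $x_v$.

\smallskip
\emph{Choice of the character.} Fix an integer $M>2c/\epsilon$. Let
$Z_v\subset G_v^M$ consist of the tuples in which some entry lies outside
$G_v^\circ$, or some $c$ of the $M$ entries have a constrained tuple of period
maps. By Theorem \ref{general}, $Z_v$ is a proper closed subset. Lemma
\ref{torsion} gives integers $e_{v,1},\dots,e_{v,M}$ for each $v$. Fix $r$ so
large that, for every $v$, the proportion in that lemma is less than
$\epsilon/2$. Let $K'$ and $E$ be as in \S\ref{inputs}.

For $1\leq j\leq M$, define a permutation $\pi_j$ of $E$ by
$\pi_j\tau=\sigma^{e_{v,j}}\tau$, where $v=\tau|_K$. Call a pair $(\chi,\tau)$
\emph{exceptional} if $(\chi^{\pi_j\tau})_j\in Z_v$. For each $\tau$, the
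proportion of characters $\chi$ making the pair exceptional is less than
$\epsilon/2$. So there is a $\chi$ for which fewer than $\epsilon|E|/2$
embeddings $\tau$ make it exceptional. Fix this $\chi$. It is nontrivial, because
the trivial character is exceptional for every $\tau$. We claim:
\begin{enumerate}
\item[$(**)$] every $E'\subset E$ with $|E'|\geq\epsilon|E|$ contains elements
$\tau_1,\dots,\tau_c$ of one $\sigma$-orbit such that
$(\Phi_{\chi^{\tau_1}},\dots,\Phi_{\chi^{\tau_c}})$ is not constrained.
\end{enumerate}
Otherwise, whenever $(\chi,\tau)$ is not exceptional, fewer than $c$ indices $j$
have $\pi_j\tau\in E'$. Then
\[M|E'|=\sum_{\tau\in E}\#\{j:\pi_j\tau\in E'\}
\leq\tfrac{\epsilon}{2}M|E|+c|E|<\epsilon M|E|,\]
which is a contradiction.

\smallskip
\emph{The two cases.} By (F) and Lemma \ref{purity}, after passing to an infinite
subset of $\Sigma$ we are in one of the following cases.
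\begin{enumerate}
\item[(a)] The representations $\rho_{x,\chi}$, for $x\in\Sigma$, are all
isomorphic. In this case put $E'=E$.
\item[(b)] There are an integer $m$ and a set $E'\subset E$, with
$|E'|\geq\epsilon|E|$, such that each $\rho_{x,\chi}$ has an $m$-dimensional
subrepresentation $W_x$ for which $\bD_\tau(W_x)$ is destabilizing for all
$\tau\in E'$.
\end{enumerate}
Choose $\tau_1,\dots,\tau_c\in E'$ by $(**)$, and let $v$ be their common
restriction to $K$. Fixed iterates of \eqref{frobenius} identify the functors
$\bD_{\tau_j}$ with $\bD_{\tau_1}$, if we forget the filtrations. By (H), we can
choose horizontal bases of the $V_{\chi^{\tau_j}}$ over $\mathcal R$ that
correspond under these identifications, for all $x\in\Sigma$ at once. In these
bases the Hodge filtrations give a point $\Phi\in\Fl^c(\mathcal R)$. Its
restriction to $x_v$ is $(\Phi_{\chi^{\tau_j}})_j$.

In case (a), an isomorphism $\rho_{x,\chi}\cong\rho_{x',\chi}$ induces the same
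matrix on every $\bD_{\tau_j}$, by naturality. So the points $\Phi(v(x))$ lie in
one orbit of the diagonal $GL_N$ on $\Fl^c$. Let $Z$ be the closure of this
orbit.

In case (b), the spaces $\bD_{\tau_j}(W_x)$ are all the same subspace of $k^N$,
again by naturality. This subspace destabilizes every entry of $\Phi(v(x))$. Let
$Z$ be the diagonal of $\Gr(m,N)^c$, which is also an orbit of the diagonal
$GL_N$.

In both cases $Z$ is small, and $\Phi(v(x))\in\Inc(Z)$ for infinitely many
$x\in\Sigma$. Apply $(*)$ to the ideal of $\Phi^{-1}(\Inc(Z))$ in $\mathcal R$.
We find that $(\Phi_{\chi^{\tau_j}})_j$ factors through $\Inc(Z)$, so it is
constrained. This contradicts the choice of $\tau_1,\dots,\tau_c$. \qed

\section{Proof of the main theorem}\label{sec:main}

\begin{prop}\label{linear}
Let $\dim A\geq2$, and let $L$ be an ample line bundle on $A$. Only finitely many
smooth hypersurfaces in $|L|(K)$ have good reduction outside $S$.
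\end{prop}

\begin{proof}
The stabilizer of a member of $|L|$ is contained in the finite group
$\ker\lambda_L$. Enlarge $K$ and $S$ so that the points of this group are
rational and its order is invertible in $\cO_{K,S}$. It suffices to treat the
hypersurfaces $H$ with a given stabilizer $\Delta$.

Let $\pi\colon A\to A'=A/\Delta$ be the quotient map. Then $H=\pi^{-1}H'$ for a
primitive smooth ample hypersurface $H'\subset A'$. The map $\pi$ extends to a
finite \'etale map of abelian schemes over $\cO_{K,S}$, under which the closure
of $H'$ pulls back to the closure of $H$. So $H'$ has good reduction outside
$S$. The kernel of $\pi^*$ on Picard groups is finite, so there are finitely many
possibilities for $\cO(H')$. Apply Theorem \ref{primitive} to each of them.
\end{proof}

\begin{thm}\label{main}
Let $\dim A\geq 2$, and let $\phi$ be an ample N\'eron--Severi class on $A$.
The smooth hypersurfaces of class $\phi$ with good reduction outside $S$ form
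finitely many orbits under translation by $A(K)$.
\end{thm}

\begin{proof}
We may assume that $\phi$ is the class of a line bundle $L$ defined over $K$,
since otherwise there are no such hypersurfaces. The line bundles of class $\phi$
form a torsor under $\widehat A(K)$, on which $A(K)$ acts through $\lambda_L$.
The image of $A(K)$ contains $(\deg\lambda_L)\widehat A(K)$, so it has finite
index by the weak Mordell--Weil theorem. Hence every hypersurface of class $\phi$
can be translated into one of finitely many linear systems. Translation by
$A(K)=\mathcal A(\cO_{K,S})$ preserves good reduction, and Proposition
\ref{linear} completes the proof.
\end{proof}

\end{document}
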